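\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,parskip}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks]{hyperref}

\makeatletter
\newtheorem*{rep@theorem}{\rep@title}
\newenvironment{reptheorem}[1]{\def\rep@title{Theorem \ref{#1}}\begin{rep@theorem}}{\end{rep@theorem}}
\makeatother

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\V}{\mathcal{V}}

\begin{document}
\title{Undecidability of the Whitney trick in dimension four}
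\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57K10, 57K40, 03D35}
\keywords{Whitney trick, link homotopy, Gordian distance, Hilbert's tenth problem}

\begin{abstract}
We prove that no algorithm can find the minimum number of intersections between immersed disks in the $4$-ball bounded by the components of a given link, or even decide whether this minimum is the one predicted by the linking numbers. Equivalently, the Gordian distance from a link to the set of homotopically trivial links, studied by Davis-Orson-Park, is not computable. For $n$-component links it cannot even be estimated to within $\varepsilon n^2$, and this order of magnitude is sharp. We also construct a single compact simply connected smooth $4$-manifold in which it is undecidable whether given homology classes are represented by disjoint immersed spheres.
\end{abstract}

\maketitle

\section{Introduction}

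In a simply connected manifold of dimension $2k\geq 6$, the Whitney trick reduces the problem of minimizing intersections between $k$-dimensional spheres or disks to a count of signs. In dimension four this count is only a lower bound. Many further obstructions are known, from Milnor's invariants to the intersection invariants of Whitney towers, and one might hope that they can be assembled into a procedure which tells us when the excess intersections can be removed by a homotopy. In this article, we show that there is no such procedure. The problem is already undecidable for disks in the $4$-ball, and for spheres in one fixed simply connected $4$-manifold.

In both settings we prove a more precise statement. A set $S\subseteq\Z$ is \emph{recursively enumerable} if some algorithm lists its elements. Examples include the set of primes, and also sets for which membership is undecidable. For each such $S$ we build a family of intersection problems, indexed by $t\in\Z$, in which the conclusion of the Whitney trick holds exactly when $t\in S$.

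\subsection{Disks in the 4-ball and Gordian distance}

Let $L=L_1\cup\dots\cup L_n$ be a link in $S^3$. Davis-Orson-Park \cite{DOP} define its \emph{homotopy trivializing number} $n_h(L)$ as the least number of crossing changes that make $L$ homotopically trivial in the sense of Milnor \cite{Mil}. By means of their relative Whitney trick, they prove \cite[Proposition 1.6]{DOP} that
\begin{equation}\label{eq:DOP}
n_h(L)=\min \sum_{i<j}\#(D_i\cap D_j),
\end{equation}
where $D_1,\dots,D_n$ range over transverse immersed disks in $B^4$ with $\partial D_i=L_i$. The minimum is attained by smooth disks, namely by the trace of a homotopy, so it is the same in the smooth and topological categories.

Write $\Lambda(L)=\sum_{i<j}|\lk(L_i,L_j)|$. If the Whitney trick were available, then $n_h(L)$ would equal $\Lambda(L)$. Davis-Orson-Park compute $n_h$ for $n\leq 3$, and show that
\begin{equation}\label{eq:bounds}
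\Lambda(L)\leq n_h(L)\leq \Lambda(L)+C_n
\end{equation}
for a constant $C_n$ depending only on $n$ \cite[Theorem 1.7]{DOP}. Bosman-Davis-Martin-Otto-Vance \cite{BDMOV} compute $n_h$ for $n=4$ and show that the best constant $C_n$ grows quadratically; see also \cite{BDMV}. Since $n_h$ is a link homotopy invariant, and link homotopy is decidable by work of Habegger-Lin \cite{HL}, it is natural to expect these computations to extend to all $n$. Our first theorem shows that they do not.

\begin{theorem}\label{thm:disks}
Let $S\subseteq\Z$ be recursively enumerable. There is a computable family of links $\{L^t\}_{t\in\Z}$ in $S^3$, all with the same number of components and the same linking numbers, such that $n_h(L^t)=\Lambda(L^t)$ if and only if $t\in S$.
\end{theorem}

Taking $S$ with undecidable membership, and adding split unknots, we obtain the following.

\begin{corollary}
For every sufficiently large $n$, there is no algorithm which decides, from a diagram of an $n$-component link $L$, whether $n_h(L)=\Lambda(L)$. In particular, $n_h$ is not computable.
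\end{corollary}

Here is the idea of the proof. Two components of $L^t$ have linking number $4$. If $n_h(L^t)=\Lambda(L^t)$, their disks in a minimal system meet in exactly four points. Each of these points determines a loop, and the linking numbers of the four loops with any third disk form a vector in $\Z^4$. These vectors are our unknowns. When two of the remaining disks are disjoint, the dot product of their vectors is a Milnor invariant of $L^t$, which we may prescribe. By giving two components a large linking number we may instead leave their dot product unconstrained. So we are asking to fill in a partially specified integer matrix subject to a bound on its rank, and this problem can simulate any Diophantine equation. Conversely, a solution produces immersed disks, which the relative Whitney trick converts into crossing changes.

Inequality \eqref{eq:bounds} determines $n_h$ up to an error of order $n^2$. Apart from the constant, no algorithm does better.

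\begin{theorem}\label{thm:approx}
There is an $\varepsilon>0$ such that, for infinitely many $n$, no algorithm estimates $n_h(L)$ to within $\varepsilon n^2$ for all $n$-component links $L$.
\end{theorem}

\subsection{Pulling apart spheres}

Following Schneiderman-Teichner \cite{ST}, we say that homology classes in a simply connected $4$-manifold $W$ can be \emph{pulled apart} if they are represented by maps $S^2\to W$ with pairwise disjoint images. Such maps may always be taken to be immersions. The pairwise intersection numbers must vanish, and for two classes this suffices \cite{Kob}. For three classes, Matsumoto \cite{Mats} found a further obstruction and Yamasaki \cite{Yam} showed that it is the only one.

Schneiderman-Teichner developed an obstruction theory for any number of spheres, using non-repeating Whitney towers. They discovered that for four spheres the indeterminacy of the obstruction is nonlinear and leads to quadratic Diophantine equations. We show that, as the number of spheres grows, every Diophantine equation appears.

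\begin{theorem}\label{thm:spheres}
Let $S\subseteq\Z$ be recursively enumerable. There is a compact simply connected smooth $4$-manifold $W$ with boundary, whose intersection form is zero, and there are classes $\alpha_0,\dots,\alpha_m,\beta\in H_2(W)$, such that
\[
\alpha_0,\ \alpha_1+t\beta,\ \alpha_2,\ \dots,\ \alpha_m
\]
can be pulled apart if and only if $t\in S$.
\end{theorem}

Thus for a suitable fixed $W$ there is no complete obstruction to pulling apart spheres whose vanishing can be checked by an algorithm. This should be contrasted with \cite[Section 3]{DOP}, where it is shown that properly immersed disks in such a manifold can always be separated if their boundaries are allowed to move.

\subsection{Comparison with other undecidability results}

The classical undecidable problems about $4$-manifolds come from complicated fundamental groups. Our ambient manifolds are simply connected, and the obstructions take values in nilpotent groups. The undecidability comes instead from Hilbert's tenth problem, as it does for the extension problem in homotopy theory \cite{CKMVW} and for smooth embedding problems in high dimensions \cite{MW}.

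We borrow two algebraic ideas. For Theorem~\ref{thm:disks}, equations are encoded in a matrix completion problem by von Staudt's constructions; Shitov \cite{Shi} uses a reduction of this kind to prove that tensor rank over $\Z$ is not computable. For Theorem~\ref{thm:spheres}, multiplication is encoded by commutators, as in the work of Roman'kov \cite{Rom} and Duchin-Liang-Shapiro \cite{DLS} on equations in nilpotent groups. Our contribution is to realize these problems exactly as intersection problems in dimension four.

Throughout, each disk or sphere may intersect itself as often as it likes. We therefore prove nothing about sliceness or the unlinking number, and we do not address the concordance questions raised in \cite{DOP}. Our examples also have many components.

\begin{question}
What is the least $n$ for which $n_h$ is not computable on $n$-component links? What is the least number of spheres for which pulling apart is undecidable?
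\end{question}

\subsection*{Organization of the paper}
Section~\ref{sec:tools} collects the tools used in both constructions. In Section~\ref{sec:disks}, we prove Theorems~\ref{thm:disks} and~\ref{thm:approx}. In Section~\ref{sec:spheres}, which is independent of Section~\ref{sec:disks}, we prove Theorem~\ref{thm:spheres}. An elementary lemma on matrices is deferred to Appendix~\ref{app}.

\subsection*{Notation and conventions}
Manifolds are smooth and oriented, and immersions are generic. Homology has integer coefficients. We write $[g,h]=ghg^{-1}h^{-1}$.

\section{Double points and nilpotent groups}\label{sec:tools}

The topological material in this section is standard, and goes back to Milnor \cite{Mil}, Casson \cite{Cas} and Dwyer \cite{Dwy}; see also \cite{FT}. We give it in the form that we need.

\subsection{Finger moves and Clifford tori}

Let $W$ be a compact simply connected $4$-manifold. Let $F=F_1\cup\dots\cup F_m$ be a union of immersed spheres in its interior and properly immersed disks, and put $E=W\sm F$. Near a double point, $F$ looks like $(\RR^2\times 0)\cup(0\times\RR^2)\subseteq\RR^4$. The torus $S^1\times S^1\subseteq E$ in such a chart is the \emph{Clifford torus} of the double point. It shows that the local meridians of the two sheets commute.

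\begin{lemma}\label{lem:geometry}\leavevmode
\begin{enumerate}[leftmargin=0.9cm,font=\upshape]
\item Let $\mu,\mu'\in\pi_1(E)$ be meridians of the same $F_l$. There is a finger move of $F_l$ through itself, in the interior of $W$ and away from the other surfaces, whose effect on $\pi_1(E)$ is to add the relation $[\mu,\mu']=1$.
\item The kernel of $H_2(E)\to H_2(W)$ is generated by the Clifford tori.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Casson's description of a finger move \cite{Cas}. For (2), let $z$ be a $2$-cycle in $E$ which bounds a $3$-chain $c$ in $W$. We may assume that $c$ lies in the interior of $W$, is transverse to $F$, and misses the double points. Then $c\cap F$ is a $1$-cycle in the domain of the immersion. This domain is a union of spheres and disks, so the $1$-cycle bounds a $2$-chain $b$ there. Delete from $b$ small disks around the preimages of the double points. Now remove a neighbourhood of $c\cap F$ from $c$, and attach the normal circle bundle over what remains of $b$. The result is a homology in $E$ from $z$ to an integer combination of Clifford tori.
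\end{proof}

The \emph{reduced free group} on $x_1,\dots,x_m$ is the quotient of the free group in which each $x_l$ commutes with all its conjugates. It is nilpotent of class at most $m$ \cite{Mil}. By Lemma~\ref{lem:geometry}(1), if $x_l$ is a meridian of $F_l$ for each $l$, then any one identity in the reduced free group can be made to hold in $\pi_1(E)$ by finitely many finger moves, without creating intersections between different $F_l$.

\subsection{Magnus expansions of surface complements}

Let $R$ be the quotient of the free associative ring $\Z\langle X_1,\dots,X_m\rangle$ by all monomials in which some variable occurs twice. The remaining monomials form an additive basis. Let $\mm$ be the ideal generated by the $X_l$, and define groups $U_k=1+\mm^k$ and $U=U_1$. Then $U_{m+1}=1$, and for $g\in U_j$ and $h\in U_k$,
\begin{equation}\label{eq:commutator}
[g,h]\equiv 1+(g-1)(h-1)-(h-1)(g-1)\pmod{\mm^{j+k+1}}.
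\end{equation}
In particular, $U_k/U_{k+1}$ is central in $U/U_{k+1}$. The ideal generated by $X_l$ has square zero, so any two conjugates of $1+X_l$ commute.

Suppose for the rest of this subsection that $H_1(E)$ is free, with basis given by meridians $\mu_1,\dots,\mu_m\in\pi_1(E)$ of $F_1,\dots,F_m$.

\begin{definition}
A \emph{$k$-expansion} of $E$ is a homomorphism $\phi\colon\pi_1(E)\to U/U_k$ with $\phi(\mu_l)=1+X_l$ for all $l$.
\end{definition}

Abelianization always gives a $2$-expansion.

\begin{lemma}\label{lem:obstruction}
A $k$-expansion $\phi$ determines a homomorphism $o_\phi\colon H_2(E)\to U_k/U_{k+1}$ with the following properties.
\begin{enumerate}[leftmargin=0.9cm,font=\upshape]
\item If $o_\phi$ is trivial, then $\phi$ lifts to a $(k+1)$-expansion.
\item Let $\rho(v_1,\dots,v_p)$ be a word with all exponent sums zero, let $C$ be the $2$-complex of the presentation $\langle v_1,\dots,v_p\mid\rho\rangle$, and let $[C]\in H_2(C)$ be the class of its $2$-cell. For any based map $f\colon C\to E$, and any lifts $\tilde v_i\in U$ of $\phi(f_*v_i)$,
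\[
o_\phi(f_*[C])=\rho(\tilde v_1,\dots,\tilde v_p)\mod U_{k+1}.
\]
\item $o_\phi$ is trivial on spherical classes and on the Clifford tori of self-intersections of each $F_l$.
\end{enumerate}
\end{lemma}

\begin{proof}
The obstruction to lifting $\phi$ through the central extension $U/U_{k+1}\to U/U_k$ lies in $H^2(E;U_k/U_{k+1})$. Since $H_1(E)$ is free, this group is $\operatorname{Hom}(H_2(E),U_k/U_{k+1})$, and we define $o_\phi$ to be the obstruction. It is natural, and on a $2$-complex it is computed by lifting the generators and evaluating the relators. This gives (2).

If $o_\phi$ is trivial, choose any lift of $\phi$. Multiplying it by a suitable homomorphism $H_1(E)\to U_k/U_{k+1}$ makes it send each $\mu_l$ to $1+X_l$, proving (1).

For (3), the obstruction pulls back to zero on $S^2$. The fundamental group of the Clifford torus at a self-intersection of $F_l$ is generated by two conjugates of $\mu_l$. Their images under $\phi$ lift to conjugates of $1+X_l$, which commute. Now apply (2) with $\rho=[v_1,v_2]$.
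\end{proof}

\begin{corollary}\label{cor:expansion}
If $F_1,\dots,F_m$ are disjoint properly immersed disks in $B^4$, with any chosen based meridians $\mu_l$, then there is a homomorphism $\pi_1(E)\to U$ sending $\mu_l$ to $1+X_l$ for all $l$.
\end{corollary}

\begin{proof}
The meridians form a basis of $H_1(E)$ by Alexander duality. By Lemmas~\ref{lem:geometry}(2) and~\ref{lem:obstruction}(3), every $o_\phi$ is trivial. So there is an $(m+1)$-expansion.
\end{proof}

\subsection{Diophantine equations}\label{sub:dio}

The Davis-Putnam-Robinson-Matiyasevich theorem \cite{Mat} states that for every recursively enumerable $S\subseteq\Z$ there is an integer polynomial $f$ such that $t\in S$ if and only if $f(t,z_2,\dots,z_k)=0$ has an integer solution. Introduce a new unknown for each step in the evaluation of $f$. This gives a finite system $\mathcal{E}_t$ in unknowns $z_1,\dots,z_r$, consisting of the equation $z_1=t$ and of equations of the forms
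\[
z_a=1,\qquad z_a+z_b=z_c,\qquad z_az_b=z_c
\]
which do not depend on $t$, such that $t\in S$ if and only if $\mathcal{E}_t$ has an integer solution. From now on we fix $S$ and such a system.

\section{The homotopy trivializing number is not computable}\label{sec:disks}

We begin by restating the system $\mathcal{E}_t$ as a problem about matrices. The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:matrix}
There are disjoint finite sets $I$ and $I'$, a subset $P\subseteq I\times I'$ which projects onto both factors, and integers $c_{ij}(t)$ for $(i,j)\in P$, each either constant or equal to $t$, with the following properties.
\begin{enumerate}[leftmargin=0.9cm,font=\upshape]
\item If $t\in S$, then there are vectors $u_l\in\Z^3$, for $l\in I\cup I'$, such that $u_i\cdot u_j=c_{ij}(t)$ for all $(i,j)\in P$.
\item If some $I\times I'$ matrix of rank at most $3$, with entries in $\frac14\Z$, has $(i,j)$-entry $c_{ij}(t)$ for all $(i,j)\in P$, then $t\in S$.
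\end{enumerate}
\end{lemma}

Call a pair of distinct elements of $I\cup I'$ \emph{prescribed} if it is $\{i,j\}$ for some $(i,j)\in P$, and \emph{free} otherwise. Two elements of $I$, or two elements of $I'$, always form a free pair. Hence any three distinct indices contain a free pair.

\subsection{Construction of the links}

Let $O$ be an unlink with components $O_l$ indexed by $\{0\}\sqcup I\sqcup I'$. Its group is free on meridians $x_l$. Choose a knot $K$ in its complement, passing through the basepoint and representing
\[
w_t=x_0^4\prod_{(i,j)\in P}[x_i,[x_j,x_0]]^{4c_{ij}(t)},
\]
with the product taken in any fixed order.

Let $\Pi$ be the quotient of the reduced free group on the $x_l$ by the relators
\begin{equation}\label{eq:relators}
[x_l,\,gx_{l'}g^{-1}],\qquad\text{for all free pairs $\{l,l'\}$ and all $g$}.
\end{equation}
Subgroups of a finitely generated nilpotent group are finitely generated. So finitely many of these relators, say $\rho_1,\dots,\rho_N$, suffice to define $\Pi$ as a quotient of the reduced free group. We fix them once and for all, independently of $t$.

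For each $\rho_k=[x_l,gx_{l'}g^{-1}]$, choose an arc from $O_l$ to $O_{l'}$ such that the meridians at its two ends, joined along the arc, are simultaneously conjugate to $x_l$ and $gx_{l'}g^{-1}$. We take these arcs to be disjointly embedded, to meet $O$ only at their ends, and to miss $K$ and the based loops $x_l$. Along each arc, push a finger of $O_l$ up to $O_{l'}$ and then through it, choosing the sign of the crossing change so that the linking number increases by one.

Let $J_l$ be the knot obtained from $O_l$ by this homotopy, and define
\[
L^t=K\cup\bigcup_l J_l .
\]
Only $K$ depends on $t$, and a diagram of $L^t$ can be computed from $t$. We have $\lk(K,J_0)=4$. The linking numbers of the free pairs are nonnegative and sum to $N$, and all other linking numbers vanish. Thus $\Lambda(L^t)=N+4$.

\subsection{From solutions to disks}

\begin{lemma}\label{lem:product}
If $t\in S$, then $w_t$ is a product of four conjugates of $x_0$ in $\Pi$.
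\end{lemma}

\begin{proof}
The vectors $(1,1,-1,-1)$, $(1,-1,1,-1)$ and $(1,-1,-1,1)$ define a linear map $\Z^3\to\Z^4$ which multiplies dot products by $4$. Apply it to the vectors of Lemma~\ref{lem:matrix}(1). We obtain vectors $a_l=(a_{l1},\dots,a_{l4})\in\Z^4$ satisfying
\begin{equation}\label{eq:moments}
\sum_{s=1}^4a_{ls}=0\quad(l\in I\cup I'),\qquad
\sum_{s=1}^4a_{is}a_{js}=4c_{ij}(t)\quad((i,j)\in P).
\end{equation}

The normal closure of $x_0$ in $\Pi$ is abelian, and we write it additively. For $l\in I\cup I'$, let $\delta_l$ be its endomorphism $h\mapsto[x_l,h]$, so that conjugation by $x_l$ is $1+\delta_l$. We claim that a composite $\delta_{l_1}\cdots\delta_{l_k}$ is zero if, for some $p<q$, the indices $l_p$ and $l_q$ are equal or form a free pair. Indeed, the image of $\delta_{l_{p+1}}\cdots\delta_{l_k}$ lies in the normal closure of $x_{l_q}$, and this commutes with $x_{l_p}$ in $\Pi$. In particular, conjugation by $x_l^a$ is $1+a\delta_l$, and every composite of three of the $\delta_l$ is zero.

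Put $g_s=\prod_{i\in I}x_i^{a_{is}}\cdot\prod_{j\in I'}x_j^{a_{js}}$. Then
\[
g_sx_0g_s^{-1}=x_0+\sum_{l\in I\cup I'}a_{ls}\,\delta_l(x_0)+\sum_{(i,j)\in P}a_{is}a_{js}\,\delta_i\delta_j(x_0).
\]
Summing over $s$ and using \eqref{eq:moments} gives $4x_0+\sum_P4c_{ij}(t)\,\delta_i\delta_j(x_0)$, which is $w_t$.
\end{proof}

\begin{proposition}\label{prop:yes}
If $t\in S$, then $n_h(L^t)=\Lambda(L^t)$.
\end{proposition}

\begin{proof}
Place the trace of the homotopy from $O$ to $\bigcup J_l$ in a collar of $\partial B^4$, and cap it off with the standard disks for $O$. This gives immersed disks $D_l$ bounded by the $J_l$, with exactly $N$ intersections between them. Write $D$ for their union. Inclusion induces a homomorphism
\[
\pi_1(S^3\sm O)\longrightarrow\pi_1(B^4\sm D)
\]
which takes each $x_l$ to a meridian of $D_l$. It takes $w_t$ to the class of $K$, because the homotopy misses $K$. It also kills each $\rho_k$, by the Clifford torus of the corresponding double point.

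By Lemma~\ref{lem:product}, in the free group $w_t$ equals $\prod_{s=1}^4g_sx_0g_s^{-1}$ modulo the $\rho_k$ and finitely many defining relators of the reduced free group. Impose the latter by finger moves of the disks $D_l$ through themselves, using Lemma~\ref{lem:geometry}(1). Now $K$ is homotopic in $B^4\sm D$ to a product of four meridians of $D_0$. Hence it bounds an immersed disk which meets $D$ in exactly four points. The resulting system has $N+4=\Lambda(L^t)$ intersections between distinct disks, and \eqref{eq:DOP} completes the proof.
\end{proof}

\subsection{From disks to solutions}

\begin{proposition}\label{prop:no}
If $n_h(L^t)=\Lambda(L^t)$, then $t\in S$.
\end{proposition}

\begin{proof}
Take immersed disks $D_K$ and $D_l$, bounded by $K$ and the $J_l$, with $\Lambda(L^t)$ intersections between distinct disks. The number of points in which any two of them meet is then exactly the linking number of their boundaries. So $D_K$ meets $D_0$ in four positive points and misses the other $D_l$. It follows that
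\begin{equation}\label{eq:K}
[K]=\prod_{s=1}^4g_sx_0g_s^{-1}\quad\text{in }G:=\pi_1\Big(B^4\sm\bigcup_l D_l\Big)
\end{equation}
for some $g_1,\dots,g_4\in G$. The abelianization of $G$ is free on the $x_l$. Let $a_{ls}$ be the coefficient of $x_l$ in the class of $g_s$. We will show that these integers satisfy \eqref{eq:moments}.

Fix $(i,j)\in P$. None of our crossing changes involved two components of $K\cup O_0\cup O_i\cup O_j$. So this link is carried to $K\cup J_0\cup J_i\cup J_j$ by an ambient isotopy supported near the arcs, which fixes $K$ and the based meridians. Thus in the group of $J_0\cup J_i\cup J_j$ we have
\begin{equation}\label{eq:Ksub}
[K]=x_0^4\,[x_i,[x_j,x_0]]^{4c_{ij}(t)}.
\end{equation}
The disks $D_0$, $D_i$ and $D_j$ are disjoint, because their boundaries have vanishing linking numbers. Corollary~\ref{cor:expansion} gives a homomorphism $\phi$ from the fundamental group of their complement to the group $U$ in the variables $X_0,X_i,X_j$, with $\phi(x_l)=1+X_l$ for $l\in\{0,i,j\}$. Both \eqref{eq:K} and \eqref{eq:Ksub} hold in this complement. Applying $\phi$, and recalling that $X_0$ cannot occur twice in a monomial, we get
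\[
\sum_{s=1}^4\phi(g_s)X_0\,\phi(g_s)^{-1}
=4X_0+4c_{ij}(t)\big(X_iX_jX_0-X_iX_0X_j-X_jX_0X_i+X_0X_jX_i\big).
\]
The coefficients of $X_i$ and $X_j$ in $\phi(g_s)$ are $a_{is}$ and $a_{js}$. Comparing the coefficients of $X_iX_0$, of $X_jX_0$ and of $X_iX_0X_j$ gives
\[
\sum_sa_{is}=0,\qquad\sum_sa_{js}=0,\qquad-\sum_sa_{is}a_{js}=-4c_{ij}(t).
\]
The homomorphism $\phi$ depends on $(i,j)$, but the integers $a_{ls}$ do not. Since every index in $I\cup I'$ occurs in a prescribed pair, this proves \eqref{eq:moments}.

The vectors $a_l$, for $l\in I\cup I'$, lie in a hyperplane of $\RR^4$. So the $I\times I'$ matrix with entries $\frac14\,a_i\cdot a_j$ has rank at most $3$. Lemma~\ref{lem:matrix}(2) shows that $t\in S$.
\end{proof}

Propositions~\ref{prop:yes} and~\ref{prop:no} together prove Theorem~\ref{thm:disks}.

\subsection{Estimating the homotopy trivializing number}

To magnify the gap in Theorem~\ref{thm:disks}, we pack many copies of $L^t$ into one link. We first recall the statement.

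\begin{reptheorem}{thm:approx}
There is an $\varepsilon>0$ such that, for infinitely many $n$, no algorithm estimates $n_h(L)$ to within $\varepsilon n^2$ for all $n$-component links $L$.
\end{reptheorem}

\begin{proof}
Choose $S$ with undecidable membership, and number the components of $L^t$ from $1$ to $d$. Let $p\geq d$ be prime. For each $(a,b)\in(\Z/p)^2$ take a copy of $L^t$ in its own ball, and give its $k^{\text{th}}$ component the label $(k,a+kb)\in\{1,\dots,d\}\times\Z/p$. Each label is used $p$ times, and two different copies share at most one label. Fuse the $p$ knots with a given label into a single knot using $p-1$ oriented bands, where each band enters only the two balls containing its ends. We obtain a link $M^t$ with $n=dp$ components and $\Lambda(M^t)=p^2\Lambda(L^t)$.

If $t\in S$, take minimal disk systems for the copies in disjoint $4$-balls and join them along the bands. This shows that $n_h(M^t)=\Lambda(M^t)$.

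Suppose $t\notin S$, and consider the sublink of $M^t$ given by the $d$ labels of one copy. Every other ball meets at most one component of this sublink. So the knots in the other balls can be shrunk, and their bands retracted, by a link homotopy. The sublink is therefore link homotopic to $L^t$. By \eqref{eq:DOP}, $n_h$ is a link homotopy invariant congruent to $\Lambda$ modulo $2$. Hence any disk system for $M^t$ has at least $\Lambda(L^t)+2$ intersections between the distinct disks of this sublink. No pair of components belongs to two of these $p^2$ sublinks, so
\[
n_h(M^t)\geq\Lambda(M^t)+2p^2=\Lambda(M^t)+2n^2/d^2 .
\]
If $\varepsilon<1/d^2$, then an estimate of $n_h(M^t)$ to within $\varepsilon n^2$ decides whether $t\in S$. So for $n=dp$ no algorithm provides such an estimate.
\end{proof}

\section{Separating an immersed sphere collection}\label{sec:spheres}

In this section no intersections between distinct surfaces are allowed, so the unknowns must be found elsewhere. They will be the classes, in the complement of the spheres, of the belt circles of certain $2$-handles. The homology classes of the spheres determine the homology classes of these circles, but leave their higher order terms free. We restate the result.

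\begin{reptheorem}{thm:spheres}
Let $S\subseteq\Z$ be recursively enumerable. There is a compact simply connected smooth $4$-manifold $W$ with boundary, whose intersection form is zero, and there are classes $\alpha_0,\dots,\alpha_m,\beta\in H_2(W)$, such that $\alpha_0,\alpha_1+t\beta,\alpha_2,\dots,\alpha_m$ can be pulled apart if and only if $t\in S$.
\end{reptheorem}

\subsection{Construction of the 4-manifold}

Introduce letters $x_1,\dots,x_4$, a letter $y_0$, and two letters $y_a,y_a'$ for each unknown $z_a$ of $\mathcal{E}_t$. Put $A=[x_1,x_2]$ and $B=[x_3,x_4]$. Let $w_1,\dots,w_q$ be the following list of words:
\[
\begin{array}{ll}
{[A,y_a]}\ \text{ and }\ [y_a,B][A,y_a']^{-1} & \text{for each unknown } z_a,\\[2pt]
{[y_a,B]}[A,B]^{-1} & \text{for each equation } z_a=1,\\[2pt]
{[y_a,B]}[y_b,B][y_c,B]^{-1} & \text{for each equation } z_a+z_b=z_c,\\[2pt]
{[y_a,y_b']}[y_c,B]^{-1} & \text{for each equation } z_az_b=z_c,\\[2pt]
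{[y_1,B]}[[y_0,x_2],B]^{-1} & \text{for the equation } z_1=t.
\end{array}
\]
The list does not depend on $t$. Put $m=4+q$, introduce further letters $x_5,\dots,x_m$, and combine the list into the single word
\[
w=\prod_{e=1}^q[w_e,x_{4+e}].
\]

Let $\V$ be the set of all the letters so far, and let $\kappa$ be one more. Form a pure braid with strands indexed by $\V\cup\{\kappa\}$, in which the strands indexed by $\V$ are vertical and the strand $\kappa$ travels around them along the loop $w$. Its closure consists of an unlink indexed by $\V$, together with a knot $K$ representing $w$. All linking numbers vanish.

Let $W$ be obtained from $B^4$ by attaching $0$-framed $2$-handles along this link. It is simply connected, its intersection form is zero, and the handles give a basis $\{h_v\}$ of $H_2(W)$ indexed by $\V\cup\{\kappa\}$. We define
\[
\alpha_0=h_\kappa,\qquad\alpha_l=h_{x_l}\quad(1\leq l\leq m),\qquad\beta=h_{y_0}.
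\]

The complement of the braid has free fundamental group on the meridians $\V\cup\{\kappa\}$. Let $\lambda_v$ be the $0$-framed longitude of the strand $v$, regarded as a word in these letters. Its exponent sums are zero, and deleting $\kappa$ from $\lambda_\kappa$ gives $w$. Assign weights by
\[
\wt(x_l)=\wt(y_0)=1,\qquad\wt(y_a)=\wt(y_a')=\wt(\kappa)=2\quad(a\geq1).
\]
The next lemma says that, to the order that will matter, the longitudes contain nothing except the word $w$.

\begin{lemma}\label{lem:longitudes}
Substitute for each letter $v$ an element $\tilde v\in U_{\wt(v)}$, and denote the resulting value of a word by a tilde. Then $\tilde\lambda_v\in U_5$ for every $v$, and $\tilde\lambda_\kappa\equiv\tilde w$ modulo $U_6$.
\end{lemma}

\begin{proof}
We first show that any set $Z$ of strands of total weight at most $6$ forms a trivial braid. This is clear if $\kappa\notin Z$. Otherwise $Z\sm\{\kappa\}$ has weight at most $4$, and we must show that deleting the letters outside $Z$ makes $w$ trivial. If $x_{4+e}\notin Z$, then $[w_e,x_{4+e}]$ becomes trivial. If $x_{4+e}\in Z$, then the letters of $w_e$ lying in $Z$ have total weight at most $3$. But $w_e$ is a product of iterated commutators, each in distinct letters of total weight $4$. Each of them loses a letter, so $w_e$ becomes trivial.

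Now consider the ordinary Magnus expansion of $\lambda_v$, a power series with one noncommuting variable for each letter. Suppose a nonconstant monomial occurs with nonzero coefficient, and let $Z$ be the set of letters in it. The coefficient is unchanged on deleting the strands outside $Z\cup\{v\}$. So these remaining strands form a nontrivial braid, and $Z\cup\{v\}$ has weight at least $7$. Thus $Z$ has weight at least $5$, and it has weight at least $7$ if $v\in Z$.

The element $\tilde\lambda_v$ is obtained by substituting $\tilde u-1\in\mm^{\wt(u)}$ for the variable of each letter $u$ in this series. Therefore $\tilde\lambda_v\in U_5$. When $v=\kappa$, the monomials involving $\kappa$ contribute elements of $\mm^7$, and the others make up the Magnus expansion of $w$.
\end{proof}

\subsection{From solutions to spheres}

\begin{proposition}\label{prop:spheresyes}
If $t\in S$, then $\alpha_0,\alpha_1+t\beta,\alpha_2,\dots,\alpha_m$ can be pulled apart.
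\end{proposition}

\begin{proof}
Let $(z_a)$ be an integer solution of $\mathcal{E}_t$. Define a homomorphism $\psi$ from the free group on $\V$ to the free group on $x_1,\dots,x_m$ by
\[
\psi(x_l)=x_l,\qquad\psi(y_0)=x_1^t,\qquad\psi(y_a)=A^{z_a},\qquad\psi(y_a')=B^{z_a}.
\]
In the reduced free group on $x_1,\dots,x_4$ we have $[x_1^t,x_2]=A^t$, because the conjugates of $x_1$ commute. We also have $[A^j,B^k]=[A,B]^{jk}$, because this group has class at most $4$. Hence every $\psi(w_e)$ is trivial there, and $\psi(w)$ is trivial in the reduced free group on $x_1,\dots,x_m$.

Let $W_0\subseteq W$ be the union of $B^4$ and the handles indexed by $\V$. It is simply connected. Its boundary is a connected sum of copies of $S^1\times S^2$, with fundamental group free on $\V$. Consider the automorphism which fixes each $x_l$ and sends every other letter $y\in\V$ to $y\psi(y)^{-1}$. It is induced by a diffeomorphism of $\partial W_0$, obtained by sliding one foot of the $S^1\times S^2$ summand $y$ around a loop in the summands $x_l$. Let $\Sigma_l\subseteq\partial W_0$ be the image under this diffeomorphism of the standard sphere dual to $x_l$. The spheres $\Sigma_1,\dots,\Sigma_m$ are disjoint. Moreover, $x_l$ is represented by a based loop meeting their union once, in a point of $\Sigma_l$, while each $y\psi(y)^{-1}$ is represented by a based loop missing them all.

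The coefficient of $h_v$ in $[\Sigma_l]$ is the intersection number of $\Sigma_l$ with the loop $v$ in $\partial W_0$. This is the exponent sum of $x_l$ in $\psi(v)$. So $[\Sigma_1]=\alpha_1+t\beta$, and $[\Sigma_l]=\alpha_l$ for $l\geq2$.

Push the $\Sigma_l$ halfway into a collar of $\partial W_0$, and let $E_0$ be their complement in $W_0$. The complement of the collar is simply connected. Pushing the loops above across the collar shows that in $\pi_1(E_0)$ each $x_l$ is a meridian of $\Sigma_l$, and each $y\psi(y)^{-1}$ is trivial. Thus $K$ represents $\psi(w)$. After finger moves of the $\Sigma_l$ through themselves, Lemma~\ref{lem:geometry}(1) makes $K$ nullhomotopic in $E_0$.

A nullhomotopy and the core of the handle $\kappa$ together form a sphere $\Sigma_0$ disjoint from the others, with $[\Sigma_0]\in\alpha_0+H_2(W_0)$. Finally, $H_2(W_0)$ is generated by spheres in $\partial W_0\subseteq E_0$. Adding copies of these to $\Sigma_0$, we arrange that $[\Sigma_0]=\alpha_0$.
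\end{proof}

\subsection{From spheres to solutions}

\begin{proposition}\label{prop:spheresno}
If $\alpha_0,\alpha_1+t\beta,\alpha_2,\dots,\alpha_m$ can be pulled apart, then $t\in S$.
\end{proposition}

\begin{proof}
Represent the classes by disjoint immersed spheres $\Sigma_0,\dots,\Sigma_m$ in the interior of $W$. Put $E=W\sm(\Sigma_1\cup\dots\cup\Sigma_m)$, and note that $E$ contains both $\partial W$ and $\Sigma_0$.

In the exact sequence $H_2(W)\to H_2(W,E)\to H_1(E)\to0$, the middle group is $\Z^m$ and the first map is given by intersection numbers with the $\Sigma_l$. That map is zero, so meridians $\mu_1,\dots,\mu_m$ form a basis of $H_1(E)$. Each letter $v$ is a loop in $\partial W$ which is freely homotopic to the boundary of the cocore of the handle $v$. The intersection number of this cocore with $\Sigma_l$ is the coefficient of $h_v$ in $[\Sigma_l]$. Hence in $H_1(E)$,
\begin{equation}\label{eq:homology}
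[x_l]=[\mu_l],\qquad[y_0]=t[\mu_1],\qquad[v]=0\ \text{ if }\wt(v)=2.
\end{equation}

The word $\lambda_v$ bounds a singular disk in $\partial W$ which runs once over the handle $v$ and over no other handle. As in Lemma~\ref{lem:obstruction}(2), it determines a class $\sigma_v\in H_2(E)$, and the image of $\sigma_v$ in $H_2(W)$ is $h_v$. By Lemma~\ref{lem:geometry}(2), $H_2(E)$ is generated by the $\sigma_v$ and the Clifford tori of self-intersections of $\Sigma_1,\dots,\Sigma_m$.

Let $\phi$ be a $k$-expansion of $E$ with $k\geq2$, and choose lifts $\tilde v\in U$ of the elements $\phi(v)$. By \eqref{eq:homology} we have $\tilde v\in U_{\wt(v)}$. By Lemma~\ref{lem:obstruction}(2), $o_\phi(\sigma_v)$ is represented by $\tilde\lambda_v$, which lies in $U_5$ by Lemma~\ref{lem:longitudes}. So $o_\phi$ is trivial if $k\leq4$. Starting from the $2$-expansion, we obtain a $5$-expansion. From now on $\phi$ denotes this expansion, and the $\tilde v$ are lifts for it.

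The classes $\sigma_\kappa$ and $[\Sigma_0]$ have the same image in $H_2(W)$, so they differ by Clifford tori. Therefore $o_\phi(\sigma_\kappa)$ is trivial, by Lemma~\ref{lem:obstruction}(3). By Lemma~\ref{lem:longitudes}, this says that $\tilde w\in U_6$.

It remains to read off a solution. Each $\tilde w_e$ lies in $U_4$. Let $\omega_e\in R$ be its part of degree $4$. By \eqref{eq:commutator} and \eqref{eq:homology}, the vanishing of the degree $5$ part of $\tilde w$ means that
\[
\sum_{e=1}^q(\omega_eX_{4+e}-X_{4+e}\,\omega_e)=0.
\]
The monomial $X_1X_2X_3X_4X_{4+e}$ can occur only in the term $\omega_eX_{4+e}$. So if $\gamma\colon U_4\to\Z$ is the homomorphism giving the coefficient of $X_1X_2X_3X_4$, then $\gamma(\tilde w_e)=0$ for every $e$.

For $g\in U_2$, let $\xi(g)$ and $\eta(g)$ be its coefficients of $X_1X_2$ and $X_3X_4$. By \eqref{eq:commutator},
\[
\gamma([g,h])=\xi(g)\eta(h)-\xi(h)\eta(g)\qquad\text{for }g,h\in U_2.
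\]
By \eqref{eq:homology}, the values of $(\xi,\eta)$ on $\tilde A$, $\tilde B$ and $[\tilde y_0,\tilde x_2]$ are $(1,0)$, $(0,1)$ and $(t,0)$. Define integers $z_a=\xi(\tilde y_a)$ for $a\geq1$. The word $[A,y_a]$ gives $\eta(\tilde y_a)=0$, and the word $[y_a,B][A,y_a']^{-1}$ gives $\eta(\tilde y_a')=z_a$. The four remaining kinds of word then give, in order,
\[
z_a-1=0,\qquad z_a+z_b-z_c=0,\qquad z_az_b-z_c=0,\qquad z_1-t=0.
\]
So $(z_a)$ is an integer solution of $\mathcal{E}_t$, and $t\in S$.
\end{proof}

Propositions~\ref{prop:spheresyes} and~\ref{prop:spheresno} together prove Theorem~\ref{thm:spheres}.

\appendix
\section{From equations to matrices}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:matrix}]
First enlarge the system $\mathcal{E}_t$ of Subsection~\ref{sub:dio}. For each original unknown $z$, add two unknowns $z'$ and $z''$ and the equations $z\cdot z=z'$ and $z\cdot z'=z''$. This does not affect solvability over $\Z$. A rational number whose cube lies in $\frac14\Z$ is an integer. So for the enlarged system, which we still call $\mathcal{E}_t$, every solution in $\frac14\Z$ is an integer solution.

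We now build the partially specified matrix. Begin with three rows and three columns, and prescribe the identity matrix where they meet. Define the \emph{coordinates} of any row to be its entries in these three columns, and the coordinates of any column to be its entries in these three rows. In a completion of rank at most $3$, every entry is the dot product of the coordinates of its row and of its column. Conversely, any choice of coordinates for the further rows and columns defines a matrix of rank $3$ by this rule.

Below we add rows and columns by listing their coordinates, where a number denotes a prescribed entry and $*$ an unprescribed one. We think of a row $(x,y,1)$ as a point of the plane, and of a column as the equation of a line. To require that a point \emph{lies on} a line is to prescribe the entry $0$ in that row and column.

Add the line $(1,-1,0)$. For each unknown $z_a$, add a point $Q_a=(*,*,1)$ lying on it, and add lines $V_a=(1,0,*)$ and $H_a=(0,1,*)$ on which $Q_a$ lies. In a completion of rank at most $3$, let $z_a$ denote the first coordinate of $Q_a$. Then $Q_a=(z_a,z_a,1)$, and $V_a$ and $H_a$ are the lines $x=z_a$ and $y=z_a$. The equations are imposed as follows.
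\begin{itemize}[leftmargin=0.9cm]
\item For $z_a=1$, prescribe the first coordinate of $Q_a$ to be $1$. For $z_1=t$, add a point $(t,0,1)$ lying on $V_1$.
\item For $z_a+z_b=z_c$, add a point $(0,*,1)$ on $H_b$, a point $(*,*,1)$ on both $V_a$ and $H_c$, and a line $(1,-1,*)$ on which both points lie. This says that $(0,z_b)$ and $(z_a,z_c)$ lie on a line of slope one, which is the required equation.
\item For $z_az_b=z_c$, add a point $(1,*,1)$ on $H_b$, a point $(*,*,1)$ on both $V_a$ and $H_c$, and a line $(*,-1,0)$ on which both points lie. This says that $(1,z_b)$ and $(z_a,z_c)$ lie on a nonvertical line through the origin, which is again the required equation.
\end{itemize}
Let $I$ be the set of rows, $I'$ the set of columns, $P$ the set of prescribed positions, and $c_{ij}(t)$ the prescribed entries. Every row and every column contains a prescribed entry.

If $t\in S$, then an integer solution of $\mathcal{E}_t$ gives integer coordinates to all the points and lines, and these coordinates are the vectors required in (1). Given a completion as in (2), the numbers $z_a$ are entries of the matrix and satisfy $\mathcal{E}_t$. They lie in $\frac14\Z$, so they are integers, and $t\in S$.
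\end{proof}

\begin{thebibliography}{99}

\bibitem{BDMOV} A.~Bosman, C.~W. Davis, T.~Martin, C.~Otto, and K.~Vance. How many crossing changes or Delta-moves does it take to get to a homotopy trivial link? Preprint, 2025.

\bibitem{BDMV} A.~Bosman, C.~W. Davis, T.~Martin, and K.~Vance. Gordian distance and clasper surgery for links. arXiv:2605.03062, 2026.

\bibitem{CKMVW} M.~\v{C}adek, M.~Kr\v{c}\'al, J.~Matou\v{s}ek, L.~Vok\v{r}\'{\i}nek, and U.~Wagner. Extendability of continuous maps is undecidable. \emph{Discrete Comput. Geom.}, 51, 2014.

\bibitem{Cas} A.~J. Casson. Three lectures on new infinite constructions in $4$-dimensional manifolds. In \emph{\`A la recherche de la topologie perdue}, Progr. Math. 62. Birkh\"auser, 1986.

\bibitem{DOP} C.~W. Davis, P.~Orson, and J.~Park. The relative Whitney trick and its applications. \emph{Selecta Math.}, 28, 2022. arXiv:2104.06449.

\bibitem{DLS} M.~Duchin, H.~Liang, and M.~Shapiro. Equations in nilpotent groups. \emph{Proc. Amer. Math. Soc.}, 143, 2015.

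\bibitem{Dwy} W.~G. Dwyer. Homology, Massey products and maps between groups. \emph{J. Pure Appl. Algebra}, 6, 1975.

\bibitem{FT} M.~H. Freedman and P.~Teichner. $4$-manifold topology I: Subexponential groups. \emph{Invent. Math.}, 122, 1995.

\bibitem{HL} N.~Habegger and X.-S. Lin. The classification of links up to link-homotopy. \emph{J. Amer. Math. Soc.}, 3, 1990.

\bibitem{Kob} K.~Kobayashi. On a homotopy version of $4$-dimensional Whitney's lemma. \emph{Math. Sem. Notes Kobe Univ.}, 5, 1977.

\bibitem{MW} F.~Manin and S.~Weinberger. Algorithmic aspects of immersibility and embeddability. \emph{Int. Math. Res. Not.}, 2024.

\bibitem{Mat} Yu.~V. Matiyasevich. \emph{Hilbert's tenth problem}. MIT Press, 1993.

\bibitem{Mats} Y.~Matsumoto. Secondary intersectional properties of $4$-manifolds and Whitney's trick. \emph{Proc. Sympos. Pure Math.}, 32, Part 2, 1978.

\bibitem{Mil} J.~Milnor. Link groups. \emph{Ann. of Math.}, 59, 1954.

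\bibitem{Rom} V.~A. Roman'kov. Unsolvability of the endomorphic reducibility problem in free nilpotent groups and in free rings. \emph{Algebra and Logic}, 16, 1977.

\bibitem{ST} R.~Schneiderman and P.~Teichner. Pulling apart $2$-spheres in $4$-manifolds. \emph{Doc. Math.}, 19, 2014.

\bibitem{Shi} Y.~Shitov. How hard is the tensor rank? arXiv:1611.01559, 2016.

\bibitem{Yam} M.~Yamasaki. Whitney's trick for three $2$-dimensional homology classes of $4$-manifolds. \emph{Proc. Amer. Math. Soc.}, 75, 1979.

\end{thebibliography}

\end{document}
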